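\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\bK}{\mathbf K}
\newcommand{\one}{\mathbf 1}
\newcommand{\s}{\sigma}
\newtheorem{theorem}{THEOREM}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\begin{document}

\begin{center}
{\sc\Large Concavity in the Covariance and the Thermodynamic Limit of Gaussian Random Energy Models}

\medskip Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
Contucci, Degli Esposti, Giardin\`a and Graffi proved that a unit Gaussian random energy model has a thermodynamic limit if its covariances satisfy
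\[
c_N(\s,\tau)\le \tfrac{N_1}{N}c_{N_1}(\pi_1\s,\pi_1\tau)+\tfrac{N_2}{N}c_{N_2}(\pi_2\s,\pi_2\tau)
\]
for a splitting $\pi$ of the sites. We show that this is needed only on average over a random splitting, which removes convexity from the hypothesis and keeps exact superadditivity. The result holds for every model at prescribed spin distribution, and without constraint when the mean Gibbs measure is uniform. A counterexample shows that some such restriction is necessary. The main step is that, on any finite set, the quenched pressure at prescribed mean Gibbs measure is concave in the covariance. We also obtain a variational formula for the limit, covering non-convex vector spin glasses on any finite alphabet, and prove that the Edwards--Anderson pressure tends to the Sherrington--Kirkpatrick pressure in high dimension.
\end{abstract}

\section{Introduction, Definitions and Results}

Guerra and Toninelli \cite{GT} derived the thermodynamic limit of the Sherrington--Kirkpatrick (SK) model from superadditivity. Contucci, Degli Esposti, Giardin\`a and Graffi \cite{CDGG} turned the argument into a criterion for arbitrary Gaussian families. Their criterion is a form of convexity, and it fails for the odd $p$-spin models with $p\ge3$ and for the bipartite model.

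For covariances that are analytic functions of an overlap matrix, convexity has lately been removed. Building on work of Aronow and Lopatto \cite{AL}, Ho \cite{Ho} proved that the limit exists, by comparing different sizes up to an error $O(N^{-1/4})$. Chen, Ho and Issa \cite{CHI} expressed it through viscosity solutions of an infinite-dimensional Hamilton--Jacobi equation. Explicit variational formulas without convexity are known for multi-species Ising models \cite{CIM,BM} and for spherical models \cite{CM,Ch}. Here we remove convexity in the general setting of \cite{CDGG}, with no error term, and we compute the limit.

The rest of this section contains the definitions and three theorems. Section 2 proves them, except for the counterexample, which is given with the applications in Section 3.

Fix a finite alphabet $S$ and put $\Sigma_N=S^N$. Ising spins correspond to $S=\{\pm1\}$.

\begin{definition}
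A \emph{model} is a sequence of centered Gaussian families $\{E_\s\}_{\s\in\Sigma_N}$ whose covariances $c_N$ satisfy $c_N(\s,\s)\le1$. For fixed $\beta>0$ we set
\[
d_N(\s,\tau)=\tfrac12\Av(E_\s-E_\tau)^2,\qquad
Z_N=\sum_\s e^{\beta\sqrt N E_\s},\qquad
\alpha_N=\frac1N\Av\log Z_N .
\]
For unit variances, $d_N=1-c_N$. The \emph{mean Gibbs measure} is $\nu_N(\s)=\Av(e^{\beta\sqrt NE_\s}/Z_N)$. The model is \emph{homogeneous} if every $\nu_N$ is uniform.
\end{definition}

\begin{remark}
A model is homogeneous as soon as each $c_N$ is invariant under a transitive group. This covers every family $E_\s=\sum_XJ_X\s_X$, where $\s_X=\prod_{i\in X}\s_i$ and the $J_X$ are independent centered Gaussians of arbitrary variances. In particular it covers all the examples of \cite{CDGG}.
\end{remark}

\begin{definition}
Let $\nu$ be a probability on a finite set $\Omega$, and $Y$ a centered Gaussian vector in $\R^\Omega$ with covariance $K$. The \emph{pressure at prescribed marginal} is
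\begin{equation}\label{Phi}
\Phi(\nu,K)=\inf_{y\in\R^\Omega}\Big\{\Av\log\sum_\s e^{Y_\s+y_\s}-\nu\cdot y\Big\}.
\end{equation}
For a probability $\mu$ on $S$ we put $\alpha_N^\mu=N^{-1}\Phi(\mu^{\otimes N},\beta^2Nc_N)$.
\end{definition}

The expression in braces is convex in $y$, and it is stationary at $y=0$ when $\nu$ is the mean Gibbs measure. Hence
\begin{equation}\label{max}
N\alpha_N=\max_\nu\Phi(\nu,\beta^2Nc_N)=\Phi(\nu_N,\beta^2Nc_N).
\end{equation}

\begin{definition}
A \emph{splitting} is a map $\pi=(\pi_1,\pi_2):\Sigma_N\to\Sigma_{N_1}\times\Sigma_{N_2}$ that permutes the coordinates and then cuts after the first $N_1$. A random splitting is \emph{uniform} if the permutation is uniform. It is \emph{admissible} if the measure $\s\mapsto\nu_{N_1}(\pi_1\s)\nu_{N_2}(\pi_2\s)$ is the same for all $\pi$ of positive probability.
\end{definition}

A deterministic splitting is always admissible. In a homogeneous model every random splitting is admissible.

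\begin{theorem}\label{T1}
Suppose that for all $N\ge\tilde N$ and all $N_1+N_2=N$ there is a random splitting such that
\begin{equation}\label{avg}
d_N(\s,\tau)\ge\E_\pi\Big[\frac{N_1}Nd_{N_1}(\pi_1\s,\pi_1\tau)+\frac{N_2}Nd_{N_2}(\pi_2\s,\pi_2\tau)\Big]
\qquad\text{for all }\s,\tau.
\end{equation}
\begin{enumerate}
\item[(a)] For every $\mu$, the sequence $N\alpha_N^\mu$ is superadditive for $N\ge\tilde N$, and $\lim\alpha^\mu_N=\sup_N\alpha^\mu_N$.
\item[(b)] If the splittings are admissible, then $N\alpha_N$ is superadditive for $N\ge\tilde N$, and $\lim\alpha_N=\sup_N\alpha_N$.
\item[(c)] Admissibility cannot be dropped from (b). There is a permutation-invariant Ising model with unit variances that satisfies \eqref{avg} with uniform splittings, and for which $\alpha_N$ has no limit for any $\beta>0$.
\end{enumerate}
\end{theorem}

The theorem of \cite{CDGG} is part (b) for deterministic splittings. The passage to random ones rests on the next theorem, which we state for the whole Parisi recursion.

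\begin{definition}
A \emph{path} on $\Omega$ is a map from $[0,1)$ to the positive semidefinite $\Omega\times\Omega$ matrices, nondecreasing for the semidefinite order $\preceq$. It is an \emph{$r$-step path} $\bK=(K_1,\dots,K_r)$ if it equals $K_k$ on $[\zeta_k,\zeta_{k+1})$, where $\zeta_k=(k-1)/r$. Let $K_0=0$, take independent Gaussian vectors $\omega_k\sim\mathcal N(0,K_k-K_{k-1})$, and define
\begin{equation}\label{rec}
X_r(y)=\log\sum_\s e^{y_\s},\qquad
X_{k-1}(y)=\frac1{\zeta_k}\log\Av e^{\zeta_kX_k(y+\omega_k)},
\end{equation}
the last step being $X_0(y)=\Av X_1(y+\omega_1)$. Set
\[
\Phi(\nu,\bK)=\inf_y\{X_0(y)-\nu\cdot y\},\qquad
\Psi(\nu,\bK)=\Phi(\nu,\bK)-\tfrac12\sum_\s\nu(\s)K_r(\s,\s).
\]
\end{definition}

These quantities do not change when the steps are subdivided. A constant path gives back \eqref{Phi}.

\begin{theorem}\label{T2}
For every finite set $\Omega$ and every probability $\nu$ on it, $\Phi(\nu,\cdot)$ and $\Psi(\nu,\cdot)$ are concave on the cone of step paths. In particular $\Phi(\nu,K)$ is concave in the covariance $K$.
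\end{theorem}

To describe the limit, let $L=L_{\s\tau}=N^{-1}\sum_i\delta_{(\s_i,\tau_i)}$. We regard probabilities $\rho$ on $S\times S$ as matrices, write $p\cdot q=\sum_{a,b}p(a,b)q(a,b)$, and put
\[
\theta_n(\rho)=\sum_{\s,\tau\in\Sigma_n}d_n(\s,\tau)\prod_{i=1}^n\rho(\s_i,\tau_i).
\]

\begin{definition}
Let $\Pi_\mu$ be the set of paths on $S$ whose values are probabilities with both marginals equal to $\mu$. With $q$ ranging over the step paths on $S$, set
\[
I_\mu(p)=\sup_q\Big\{\Psi(\mu,q)+\frac12\int_0^1p\cdot q\Big\},\qquad
\cP(\mu,\theta)=\inf_{p\in\Pi_\mu}\Big\{I_\mu(p)+\frac{\beta^2}2\int_0^1\theta(p)\Big\}.
\]
\end{definition}

The functional $I_\mu$ involves a single spin and does not depend on the model.

\begin{theorem}\label{T3}
Every model satisfies $\alpha_N^\mu\le\cP(\mu,\theta_N)$ for all $N$ and $\mu$. Suppose that
\begin{equation}\label{samp}
\varepsilon_n:=\limsup_{N\to\infty}\max_{\s,\tau\in\Sigma_N}\big[\theta_n(L_{\s\tau})-d_N(\s,\tau)\big]_+\longrightarrow0\qquad(n\to\infty),
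\end{equation}
as is the case when \eqref{avg} holds with uniform splittings. Then $\theta=\lim\theta_n$ exists pointwise, and $\alpha_N^\mu\to\cP(\mu,\theta)$ for every $\mu$. Moreover
\begin{equation}\label{formula}
\lim_{N\to\infty}\alpha_N=\sup_\mu\cP(\mu,\theta)
\end{equation}
in each of the following cases, of which the last two imply \eqref{samp}:
\begin{enumerate}
\item[(i)] the model is homogeneous and satisfies \eqref{samp}; the uniform $\mu$ is then optimal;
\item[(ii)] $\max_{\s,\tau}|d_N(\s,\tau)-\theta(L_{\s\tau})|\to0$ for some continuous function $\theta$;
\item[(iii)] for $N\ge\tilde N$, \eqref{avg} holds for every deterministic splitting.
\end{enumerate}
\end{theorem}

\begin{remark}
Case (iii) identifies the limit found in \cite{CDGG} for all permutation-invariant covariances, continuous or not. In case (ii), existence of the limit can also be deduced from \cite{Ho} by approximation, and the new point is the formula.
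\end{remark}

\begin{remark}
For a two-point set $\Omega$, Theorem \ref{T2} is known: see \cite{CIM} for uniform $\nu$, and \cite{BM} for general $\nu$ and further references. Those papers deduce from it Hopf formulas of the type \eqref{formula}, within Mourrat's Hamilton--Jacobi approach. Our proof of Theorem \ref{T2} adapts the $L^2$ method of Cordero-Erausquin \cite{CE} for the matrix-valued Pr\'ekopa theorem of Raufi \cite{Ra}. Lemma \ref{Lconc} is a discrete version of estimates in \cite{AL,Ho,CHI,BM}. Its key idea, log-concavity of the disorder given one configuration, is due to \cite{AL}.
\end{remark}

\section{Proof}

The function $X_0$ increases in each $y_\s$. Sending $y_\s\to-\infty$ where $\nu(\s)=0$, we may therefore always replace $\Omega$ by the support of $\nu$.

Given $y$, put $Y_k=y+\omega_1+\dots+\omega_k$. Let $\E$ refer to the law of $(\omega_1,\dots,\omega_r,\s)$ with density
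\begin{equation}\label{tilt}
\exp\Big(Y_r(\s)-\frac1r\sum_{k=1}^rX_k(Y_k)\Big)
=e^{Y_r(\s)-X_r(Y_r)}\prod_{k=1}^re^{\zeta_k(X_k(Y_k)-X_{k-1}(Y_{k-1}))}
\end{equation}
with respect to the Gaussian law times counting measure. Write $\E_k$ for conditioning on $\omega_1,\dots,\omega_k$, and set $G_k=\nabla X_k(Y_k)$, $A_k=\nabla^2X_k(Y_k)$. Differentiating \eqref{rec} gives
\begin{equation}\label{GA}
G_{k-1}=\E_{k-1}G_k,\qquad A_{k-1}=\E_{k-1}A_k+\zeta_k\Cov_{k-1}(G_k).
\end{equation}
Thus $G_k$ is the conditional law of $\s$. The matrices $V_k=\diag G_k-G_kG_k^T$ obey the second recursion with $1$ in place of $\zeta_k$, and $A_r=V_r$. By downward induction,
\begin{equation}\label{AV}
A_k\succeq\frac kr\,V_k .
\end{equation}
In particular $A_0=\E A_1$ is positive definite on $\one^\perp$. Also $X_0(y)\ge\max_\s y_\s$. So the infimum defining $\Phi$ is attained at a unique $y\perp\one$, which depends continuously on $\bK$ and satisfies $G_0=\nu$. At this $y$ we put
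\[
\rho_k=\E\,G_kG_k^T .
\]
Each $\rho_k$ is a probability on $\Omega^2$ with marginals $\nu$, and we write $\rho_k(f)$ for its integrals. Since $G_k$ is a martingale, $(\rho_1,\dots,\rho_r)$ is an $r$-step path.

\begin{lemma}[\bf Interpolation]\label{Lint}
Along a $C^1$ curve of $r$-step paths,
\begin{equation}\label{der}
\frac d{ds}\Psi(\nu,\bK)=-\frac1{2r}\sum_{k=1}^r\rho_k(\dot K_k).
\end{equation}
Moreover:
\begin{enumerate}
\item[(a)] If $|K_k-K'_k|(\s,\tau)\le e(\s)+e(\tau)$ for all $k,\s,\tau$, then $|\Psi(\nu,\bK)-\Psi(\nu,\bK')|\le\nu\cdot e$.
\item[(b)] Let $d[K](\s,\tau)=\frac12K(\s,\s)+\frac12K(\tau,\tau)-K(\s,\tau)$. If $d[K]\ge d[K']-\varepsilon$ entrywise, then $\Phi(\nu,K)\ge\Phi(\nu,K')-\varepsilon/2$.
\item[(c)] $\Phi$ and $\Psi$ are additive when $\nu$ is a product measure and $\bK$ is a sum of paths on the factors.
\item[(d)] If $p$ is an $r$-step path, the supremum defining $I_\mu(p)$ may be restricted to $r$-step paths.
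\end{enumerate}
\end{lemma}

\begin{proof}
Gaussian integration by parts gives, at fixed $y$,
\[
\dot X_0=\tfrac12\sum_k\E\tr\big[(\dot K_k-\dot K_{k-1})(A_k+\zeta_kG_kG_k^T)\big].
\]
By \eqref{GA}, $\E[A_{k+1}+\zeta_{k+1}G_{k+1}G_{k+1}^T]=\E[A_k+\zeta_{k+1}G_kG_k^T]$. Also $A_r+G_rG_r^T=\diag G_r$. Summation by parts and evaluation at the minimizer give \eqref{der}.

Integrating along a segment proves (a). It also proves (b), since for $r=1$ the formula reads $\dot\Phi=\frac12\rho_1(d[\dot K])$. For (c), take for $y$ the sum of the minimizers of the factors. The recursion then splits, and $G_0$ is the required product.

For (d), let $\bar q$ be obtained by averaging a step path $q$ over each of the $r$ intervals. Then $\int p\cdot q=\int p\cdot\bar q$. In a common subdivision, the derivative of $\Psi(\mu,\cdot)$ along the segment from $\bar q$ to $q$ is $-\frac12\int\rho\cdot(q-\bar q)$. This is nonpositive, because $(\rho(u)-\rho(v))\cdot(q(u)-q(v))\ge0$ for all $u,v$.
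\end{proof}

\noindent{\bf Proof of THEOREM \ref{T2}.}
We propagate a differential inequality through the recursion. Let $s\in[0,1]$ be a parameter, and let $\nabla$ act on $y$. The letter $D$ denotes an operator
\[
D=c\,\partial_s+\sum_{i,j\in\Omega}B_{ij}\partial_i\partial_j
\]
with constant coefficients and $B$ symmetric. Coefficients that we choose depending on a point are frozen at that point and are not differentiated.

For $0<\zeta\le1$, let $\mathcal C_\zeta$ be the class of smooth functions $X(s,y)$ with the following properties, where $G=\nabla X$ and $A=\nabla^2X$.
\begin{enumerate}
\item[(C1)] Each derivative of positive order is bounded, $X(s,y+x\one)=X(s,y)+x$ for $x\in\R$, and $G_i\ge C^{-1}e^{-C|y|}$ for some $C$.
\item[(C2)] $A\succeq\zeta(\diag G-GG^T)$.
\item[(C3)] At every point and for every $D$,
\[
\min_{u\in\R^\Omega}(D+u\cdot\nabla)^2X+2\zeta\tr(BABA)\le0 .
\]
\end{enumerate}
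Since $A\succeq0$, we have $\tr(BABA)\ge0$. Hence $\mathcal C_\zeta\subset\mathcal C_{\zeta'}$ for $\zeta'\le\zeta$.

We restate (C2) and (C3) in terms of $U=e^{\zeta X}$ and $g=\nabla^2U$. Condition (C2) becomes
\begin{equation}\label{C2}
g\succeq\zeta\diag\nabla U .
\end{equation}
For $T=D+u\cdot\nabla$ we have $TU=\zeta Uf$ with $f=TX+\zeta G^TBG$. Furthermore,
\begin{gather*}
T(Uf)=U(\zeta f^2+Tf+2\zeta G^TB\nabla f),\qquad \nabla f=\nabla TX+2\zeta ABG,\\
Tf=T^2X+2\zeta G^TB\nabla TX+2\zeta\tr(BABA).
\end{gather*}
Collecting terms,
\[
\frac{T^2U}{\zeta U}=\zeta f^2+(T+2\zeta BG\cdot\nabla)^2X+2\zeta\tr(BABA).
\]
Adding $x\one$ to $u$ adds $x$ to $f$ and leaves the other two terms unchanged. So (C3) is equivalent to
\begin{equation}\label{C3}
Q(D):=\min_u(D+u\cdot\nabla)^2U\le0\qquad\text{at every point, for every }D.
\end{equation}
At each point $Q$ is a quadratic form in $D$, with bilinear form
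\[
Q(D,D')=DD'U-(\nabla DU)^Tg^{-1}\nabla D'U .
\]

\begin{lemma}[\bf Propagation]\label{Lprop}
Let $X\in\mathcal C_\zeta$ and $\omega\sim\mathcal N(0,\Delta_s)$, where $\Delta_s$ is positive definite and affine in $s$. Then $\zeta^{-1}\log\Av e^{\zeta X(s,y+\omega)}$ belongs to $\mathcal C_\zeta$.
\end{lemma}

\begin{proof}
Put $\tilde U(s,y)=\Av U(s,y+\omega)$. By the heat equation, applying $\partial_s$ to $\tilde U$ amounts to applying $\partial_s+\frac12\sum\dot\Delta_{ij}\partial_i\partial_j$ under the average. Each derivative of $U$ is bounded by a multiple of $U$, so the same is true of $\tilde U$. Averaging also preserves exponential upper and lower bounds, the rule for shifts along $\one$, and the linear inequality \eqref{C2}. This gives (C1) and (C2).

For (C3), fix $(s,y)$ and let $\gamma$ be the law of $y+\omega$. Its density is $e^{-W}$ with $W$ convex. The heat equation only changes the matrix $B$ in $D$, so it suffices to prove that, for every $D$,
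\begin{equation}\label{goal}
\min_u\int(D+u\cdot\nabla)^2U\,d\gamma\le0 .
\end{equation}
For $\R^\Omega$-valued functions use the scalar product $(f,h)=\int f^Tgh\,d\gamma$. The function $b=g^{-1}\nabla DU$ grows at most exponentially, by (C1) and \eqref{C2}, so it has finite norm. Completing the square shows that the left side of \eqref{goal} equals
\begin{equation}\label{square}
\int Q(D)\,d\gamma+\min_u\|b+u\|^2 .
\end{equation}

Define $\cL h=\sum_ie^Wg^{-1}\partial_i(e^{-W}g\,\partial_ih)$. For $h\in C_c^\infty$ and smooth $f$ we have $(f,\cL h)=-\sum_i(\partial_if,\partial_ih)$. We claim that the orthogonal complement of $\cL C_c^\infty$ consists of the constants. An element $f$ of it solves $\cL f=0$ weakly, and is smooth because the principal part of $\cL$ is the Laplacian. For a scalar cutoff $\chi$, the equation $(\cL f,\chi^2f)=0$ gives
\[
\sum_i\|\partial_i(\chi f)\|^2=\sum_i\|(\partial_i\chi)f\|^2 .
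\]
Taking $\chi=1$ on larger and larger balls, with $\sup|\nabla\chi|\to0$, shows that $f$ is constant. Consequently
\begin{equation}\label{dual}
\min_u\|b+u\|^2=\sup_{h\in C_c^\infty}\big\{-2(b,\cL h)-\|\cL h\|^2\big\}.
\end{equation}

Given $h$, attach to each point the operator $M=\sum_{i,j}(\partial_ih_j)\partial_i\partial_j$, with frozen coefficients. Then $\nabla MU=\sum_i(\partial_ig)\partial_ih$. Differentiating $gb=\nabla DU$ gives $g\,\partial_ib=\partial_i\nabla DU-(\partial_ig)b$, and therefore
\begin{equation}\label{cross}
-(b,\cL h)=\sum_i(\partial_ib,\partial_ih)=\int Q(D,M)\,d\gamma .
\end{equation}
Next we use the two identities
\begin{gather*}
\partial_j\cL h=\cL\partial_jh+\sum_i\big[\partial_j(g^{-1}\partial_ig)-\partial_i\partial_jW\big]\partial_ih,\\
\sum_{i,j}(\partial_jh)^Tg\,\partial_j(g^{-1}\partial_ig)\,\partial_ih
=\sum_{i,j}(\partial_jh)^T\big[\partial_i\partial_jg-(\partial_jg)g^{-1}\partial_ig\big]\partial_ih=Q(M).
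\end{gather*}
Inserted in $\|\cL h\|^2=-\sum_j(\partial_j\cL h,\partial_jh)$, they yield
\[
\|\cL h\|^2=\sum_{i,j}\|\partial_i\partial_jh\|^2+\sum_{i,j}(\partial_i\partial_jW)\,(\partial_ih,\partial_jh)-\int Q(M)\,d\gamma\ \ge\ -\int Q(M)\,d\gamma .
\]
Together with \eqref{dual} and \eqref{cross}, this bounds \eqref{square} by
\[
\sup_h\int\big[Q(D)+2Q(D,M)+Q(M)\big]d\gamma=\sup_h\int Q(D+M)\,d\gamma .
\]
The last integrand is nonpositive by \eqref{C3}.
\end{proof}

Now let $\bK(s)$ be a segment of $r$-step paths. By Lemma \ref{Lint}(a) we may assume that all increments are positive definite. We may also replace $\zeta_1=0$ by a small positive number: as $X_1$ is Lipschitz, this changes $X_0$ by $O(\zeta_1)$ uniformly.

The function $X_r$ belongs to $\mathcal C_1$, because $U=\sum_ie^{y_i}$ is annihilated by $D+u\cdot\nabla$ when $u_i=-B_{ii}$. Lemma \ref{Lprop} and the inclusions between the classes then give $X_0\in\mathcal C_{\zeta_1}$. By (C2) and the implicit function theorem, the minimizer $y(s)\perp\one$ is smooth. At that point (C3) gives
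\[
\frac{d^2}{ds^2}\min_y\{X_0(s,y)-\nu\cdot y\}=\min_u(\partial_s+u\cdot\nabla)^2X_0\le0 .
\]
So $\Phi$ is concave, and $\Psi$ differs from it by a linear term. \qed

\medskip
Combining Theorem \ref{T2} with \eqref{der} gives the tangent inequality
\begin{equation}\label{tan}
\Psi(\nu,\bK')\le\Psi(\nu,\bK)-\frac1{2r}\sum_k\rho_k(K'_k-K_k),
\end{equation}
where the $\rho_k$ are those of $\bK$.

\begin{remark}
For the energy $\sum_X\sqrt{t_X}J_X\s_X$ with standard $J_X$, concavity of $\Av\log Z$ in the variances $t_X>0$ has a shorter proof. Put $v_X=\dot t_X(\s_X-\tau_X)/(2\sqrt{t_X})$. The second derivative along a segment is half the quenched two-replica average of $(v\cdot J)^2-|v|^2$. Given the replicas $\s,\tau$, the law of $J$ has a log-concave density with respect to the standard Gaussian law. It is invariant under $J_X\mapsto\s_X\tau_XJ_X$, which changes the sign of $v\cdot J$. So $v\cdot J$ is centered, and its variance is at most $|v|^2$ by the Brascamp--Lieb inequality \cite{BL}.
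\end{remark}

\noindent{\bf Proof of THEOREM \ref{T1}(a),(b).}
Put $K^{N}=\beta^2Nc_N$ and
\[
K_\pi(\s,\tau)=K^{N_1}(\pi_1\s,\pi_1\tau)+K^{N_2}(\pi_2\s,\pi_2\tau).
\]
Suppose that $\nu(\s)=\nu'(\pi_1\s)\nu''(\pi_2\s)$ for almost every $\pi$. Lemma \ref{Lint}(b), Theorem \ref{T2} and Lemma \ref{Lint}(c), in this order, give
\[
\Phi(\nu,K^N)\ge\Phi(\nu,\E_\pi K_\pi)\ge\E_\pi\Phi(\nu,K_\pi)=\Phi(\nu',K^{N_1})+\Phi(\nu'',K^{N_2}).
\]
For (a) take tensor powers of $\mu$. For (b) take $\nu'=\nu_{N_1}$, $\nu''=\nu_{N_2}$ and use \eqref{max}. Jensen's inequality gives $0\le\alpha_N^\mu\le\alpha_N\le\log|S|+\beta^2/2$. Removing blocks of size $n$ until boundedly many sites remain, we get $\liminf\alpha_N\ge\alpha_n$ for every $n$, and likewise for $\alpha_N^\mu$. Part (c) is proved in Section \ref{counter}. \qed

\medskip
\noindent{\bf Proof of THEOREM \ref{T3}.}
We need three more lemmas.

\begin{lemma}[\bf Change of marginal]\label{Lmarg}
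Let $(\s,\s')$ be a coupling of $\nu$ on $\Omega$ and $\nu'$ on $\Omega'$, and let $\kappa(\s,\s')=\mathbb P(\s'|\s)$. For every step path $\bK$ on $\Omega'$,
\begin{equation}\label{chan}
\Phi(\nu,\kappa\bK\kappa^T)\le\Phi(\nu',\bK)+H(\s|\s'),
\end{equation}
where $H$ is the conditional entropy. If $\Omega=\Omega'=\Sigma_N$, then replacing $\nu$ by $\nu'$ changes $\Phi(\cdot,\bK)$ and $\Psi(\cdot,\bK)$ by $o(N)$, uniformly for fixed $C$, in either of the following cases:
\begin{enumerate}
\item[(a)] $|K_k|\le CN$ entrywise and $\mathbb P(\s\ne\s')\to0$;
\item[(b)] the $K_k$ are $C$-Lipschitz in each argument for the Hamming distance, and the mean distance between $\s$ and $\s'$ is $o(N)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $b_\s=\sum_{\s'}\kappa(\s,\s')\log\mathbb P(\s|\s')$. By Jensen's inequality, for $x\in\R^{\Omega'}$,
\[
\sum_\s e^{(\kappa x+b)_\s}\le\sum_{\s,\s'}\kappa(\s,\s')\mathbb P(\s|\s')e^{x_{\s'}}\le\sum_{\s'}e^{x_{\s'}}.
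\]
The recursion \eqref{rec} preserves this comparison if we use the fields $\kappa\omega_k$ on the left. Since $\nu\cdot(\kappa y+b)=\nu'\cdot y-H(\s|\s')$, we obtain \eqref{chan}.

In both cases $H(\s|\s')=o(N)$, by Fano's inequality applied to each site. Also $|\kappa K_k\kappa^T-K_k|(\s,\tau)\le e(\s)+e(\tau)$ with $\nu\cdot e=o(N)$. Here $e(\s)$ is $2CN\,\mathbb P(\s'\ne\s|\s)$ in case (a), and $C$ times the conditional mean distance in case (b). Apply Lemma \ref{Lint}(a), and then exchange $\nu$ and $\nu'$.
\end{proof}

Let $\Lambda(\s,\tau)=\sum_i1_{\{\s_i=\tau_i\}}$.

\begin{lemma}[\bf Concentration]\label{Lconc}
Let $\nu$ be uniform on $\Omega\subset\Sigma_N$, let $r\ge2$, and suppose that $K_k-K_{k-1}\succeq\eta\Lambda$ for all $k$, with $\eta>0$. Let $R(\s,\tau)=\sum_iw_i\varphi(\s_i,\tau_i)$, where $|\varphi|\le1$ and $w$ is a probability vector. If a group acting transitively on $\Omega$ preserves $\bK$ and $R$, then
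\[
\frac1r\sum_k\Var_{\rho_k}R\le12|S|\Big(\frac1r+\frac{r^2}\eta\sum_iw_i^2\Big).
\]
\end{lemma}

\begin{proof}
Write $\omega_k(\tau)=\omega_k'(\tau)+\sqrt\eta\sum_iz_k(i,\tau_i)$, where the $z_k(i,a)$ are independent standard Gaussians and $\omega_k'$ is a linear function of further ones. Condition the law \eqref{tilt} on $\s$, and indicate this by a superscript. Since the $X_k$ are convex, the standard variables now have a density $e^{-W}$ with $\nabla^2W\succeq\mathrm{Id}$. By the Brascamp--Lieb inequality \cite{BL}, the variance of a linear form in them is at most its squared norm.

Put $f=R(\s,\cdot)$, $v(i,a)=w_i\varphi(\s_i,a)$ and $m_k=G_k\cdot f$. Let $\partial_{(k)}$ be the derivative in the direction that adds $v/\sqrt\eta$ to $z_k$ and, if $k<r$, subtracts it from $z_{k+1}$. This direction adds $f$ to $Y_k$ and fixes the other $Y_j$. Hence $\partial_{(k)}W=m_k/r+\ell_k$ up to a constant, where $\ell_k=v\cdot(z_k-z_{k+1})/\sqrt\eta$ and $z_{r+1}=0$. Integration by parts and the variance bound give
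\begin{equation}\label{ibp}
\E^\s\partial_{(k)}F=\Cov^\s(F,m_k/r+\ell_k),\qquad
\Var^\s\ell_k\le\lambda^2:=\frac{2|S|}\eta\sum_iw_i^2 .
\end{equation}

Let $k'=k+1$ for $k<r$, and $k'=r-1$ for $k=r$. Put $s_k^2=\Var^\s m_k$ and $e_k^2=\E^\s(m_k-m_{k'})^2$. Since $\partial_{(k')}m_k=0$, \eqref{ibp} gives $\Cov^\s(m_k,m_{k'})\le r\lambda s_k$. Since $\Cov^\s(m_k,m_k-m_{k'})\le s_ke_k$, it follows that
\[
s_k\le e_k+r\lambda .
\]
On the other hand $\partial_{(k)}m_k=f^TA_kf\ge f^TV_kf/r$ by \eqref{AV}. So \eqref{ibp} also gives
\[
\E^\s f^TV_kf\le s_k^2+r\lambda s_k .
\]
Under $\rho_k$, the law of $\tau$ given $\s$ is $\E^\s G_k$. Therefore
\[
\Var_{\rho_k}(R\,|\,\s)=s_k^2+\E^\s f^TV_kf\le6e_k^2+6r^2\lambda^2 .
\]
By transitivity, the conditional mean of $R$ does not depend on $\s$. Finally,
\[
(m_k-m_{k'})^2\le|S|\sum_iw_i\sum_a\big(G_k\{\tau_i=a\}-G_{k'}\{\tau_i=a\}\big)^2 .
\]
Orthogonality of martingale increments gives $\sum_k\E e_k^2\le2|S|$, and the lemma follows.
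\end{proof}

Define $\xi_n$ as $\theta_n$, with $c_n$ in place of $d_n$. The kernel $\xi_n(L_{\s\tau})$ is the average of $c_n$ over $n$ sites sampled with replacement. It is therefore a covariance on $\Sigma_N$, and $d[\xi_n(L)]=\theta_n(L)$. The \emph{type} of a configuration is its empirical distribution on $S$.

\begin{lemma}[\bf Polynomial models]\label{Lpoly}
Fix $n$. For the model with covariance $\xi_n(L)$ we have $\alpha_N^\mu\to\cP(\mu,\theta_n)$ and $\alpha_N\to\sup_\mu\cP(\mu,\theta_n)$.
\end{lemma}

\begin{proof}
Write $\xi=\beta^2\xi_n$. Let $\mu_N\to\mu$ be types, along any sequence of sizes, and let $u_N$ be uniform on the configurations of type $\mu_N$. We shall prove that
\begin{equation}\label{slice}
\frac1N\Psi(u_N,N\xi(L))\longrightarrow\inf_{p\in\Pi_\mu}\Big\{I_\mu(p)-\frac12\int\xi(p)\Big\}.
\end{equation}
Since $\beta^2\theta_n(p)=\xi(\diag\mu)-\xi(p)$, this says that $N^{-1}\Phi(u_N,N\xi(L))\to\cP(\mu,\theta_n)$.

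Both claims follow from \eqref{slice}. First, $u_N$ and $\mu^{\otimes N}$ can be coupled at mean distance $o(N)$, so Lemma \ref{Lmarg}(b) applies. Second, by symmetry $\Phi(u_N,N\xi(L))$ is the mean logarithm of the partition function restricted to type $\mu_N$. There are polynomially many types, so Gaussian concentration shows that the maximum of these quantities is $N\alpha_N+O(\sqrt{N\log N})$. Compactness of the set of $\mu$ then gives the limit of $\alpha_N$.

To prove \eqref{slice}, fix $r\ge2$ and $\eta=r^{-2}$. For $t\in[0,1]$ and an $r$-step path $q$ on $S$, set
\[
K_k=Nt\,\xi(L)+Nq_k\cdot L+k\eta\Lambda,\qquad F(t,q)=\frac1N\Psi(u_N,\bK),\qquad P_k(t,q)=\rho_k(L).
\]
Then $P(t,q)$ is an $r$-step path in $\Pi_{\mu_N}$, continuous in $(t,q)$. Write $\approx$ and $\lesssim$ for relations valid up to $Cr^{-1/2}+o(1)$ as $N\to\infty$. The constant $C$ depends only on $\xi$ and $S$, and the $o(1)$ is uniform for bounded $q$. Formula \eqref{der} and Lemma \ref{Lconc}, applied to the entries of $L$, give along a curve $q(t)$
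\begin{equation}\label{HJ}
\frac d{dt}F(t,q)=-\frac1{2r}\sum_k\rho_k(\xi(L))-\frac12\int P\cdot\dot q\ \approx\ -\frac12\int\xi(P)-\frac12\int P\cdot\dot q .
\end{equation}
Lemmas \ref{Lint}(a),(c) and \ref{Lmarg}(b) give
\[
F(1,0)\approx N^{-1}\Psi(u_N,N\xi(L)),\qquad F(0,q)\approx\Psi(\mu,q).
\]

\emph{Lower bound.} Pass to a subsequence that realizes $\liminf F(1,0)$ and along which $P(1,0)$ tends to some $p\in\Pi_\mu$. The tangent inequality \eqref{tan} at $(1,0)$ gives, for every $r$-step path $q$,
\[
\Psi(\mu,q)+\frac12\int p\cdot q-\frac12\int\xi(p)\ \lesssim\ F(1,0).
\]
Let $N\to\infty$, take the supremum over $q$ using Lemma \ref{Lint}(d), and let $r\to\infty$.

\emph{Upper bound.} We choose the interpolation adaptively, in the manner of \cite{BaM}. Fix $p\in\Pi_\mu$, and let $\bar p$ be obtained by averaging it over each of the $r$ intervals. Monotonicity gives $\int|p-\bar p|\le C/r$. On symmetric matrices $\xi(\rho)=\beta^2\tr(c_n\rho^{\otimes n})$, so $0\preceq\nabla\xi(\rho)\preceq\nabla\xi(\rho')$ whenever $0\preceq\rho\preceq\rho'$. Consider the equation
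\[
q(1)=0,\qquad-\dot q_k(t)=\int_0^1\nabla\xi\big(xP_k(t,q(t))+(1-x)\bar p_k\big)\,dx .
\]
Its right side is bounded and continuous, with values in the closed convex cone of $r$-step paths. By Peano's theorem there is a solution on $[0,1]$ in this cone, bounded uniformly in $N$. It satisfies $-(P_k-\bar p_k)\cdot\dot q_k=\xi(P_k)-\xi(\bar p_k)$. Hence \eqref{HJ} gives
\[
\frac d{dt}\Big[F(t,q(t))+\frac12\int\bar p\cdot q(t)\Big]\approx-\frac12\int\xi(\bar p)\approx-\frac12\int\xi(p).
\]
Integrating in $t$, and using $\int\bar p\cdot q(0)=\int p\cdot q(0)$, we obtain
\[
F(1,0)\approx\Psi(\mu,q(0))+\frac12\int p\cdot q(0)-\frac12\int\xi(p)\le I_\mu(p)-\frac12\int\xi(p).
\]
Letting $N\to\infty$ and then $r\to\infty$ completes the proof of \eqref{slice}.
\end{proof}

We return to an arbitrary model. For a permutation $\pi$ of the $N$ sites, let $\pi_1\s,\dots,\pi_m\s$ be the first $m$ blocks of length $n$ of the permuted configuration, and put
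\[
K_\pi(\s,\tau)=\beta^2n\sum_{j=1}^mc_n(\pi_j\s,\pi_j\tau).
\]

\emph{The bound at finite size.} Take $N=mn$. Then $\Phi(\mu^{\otimes N},K_\pi)=N\alpha_n^\mu$. Comparing sampling with and without replacement, the average of $K_\pi$ over all $\pi$ is $\beta^2N\xi_n(L)+O(n^2)$. Theorem \ref{T2} and Lemmas \ref{Lint}(b) and \ref{Lpoly} give $\alpha_n^\mu\le\cP(\mu,\theta_n)$ as $m\to\infty$.

If \eqref{avg} holds with uniform splittings, iterating it gives $\beta^2Nd_N\ge\E_\pi d[K_\pi]$ with $mn=N-O(1)$. The same comparison of samples then proves \eqref{samp}, with $\varepsilon_n=0$.

\emph{The limit of $\alpha_N^\mu$.} Under \eqref{samp}, Lemmas \ref{Lint}(b) and \ref{Lpoly} give
\[
\liminf_N\alpha_N^\mu+\tfrac12\beta^2\varepsilon_n\ge\cP(\mu,\theta_n)\ge\alpha_n^\mu .
\]
So $\alpha_n^\mu$ and $\cP(\mu,\theta_n)$ have a common limit $a$. Averaging \eqref{samp} under $\rho^{\otimes N}$ gives
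\begin{equation}\label{mono}
\theta_N(\rho)\ge\theta_n(\rho)-\varepsilon_n-o(1)\qquad(N\to\infty),
\end{equation}
uniformly in $\rho$. Hence $\theta=\lim\theta_n$ exists, and dominated convergence gives $a\le\cP(\mu,\theta)$.

Conversely, take paths $p^N$ that attain $\cP(\mu,\theta_N)$ up to $1/N$. By Helly's theorem, a subsequence converges pointwise to some $p\in\Pi_\mu$. As a supremum of continuous affine functionals, $I_\mu$ is lower semicontinuous. With \eqref{mono} this gives
\[
a\ge I_\mu(p)+\frac{\beta^2}2\Big(\int\theta_n(p)-\varepsilon_n\Big)\qquad\text{for every }n.
\]
Letting $n\to\infty$, we conclude that $a=\cP(\mu,\theta)$.

\emph{The limit of $\alpha_N$.} Since $\alpha_N\ge\alpha_N^\mu$, only the upper bound in \eqref{formula} remains. In case (i), $\alpha_N=\alpha_N^\mu$ for the uniform $\mu$. In case (ii), the law of large numbers gives $\theta_n\to\theta$ uniformly, so \eqref{samp} holds. By \eqref{max} and Lemma \ref{Lint}(b), $\alpha_N$ is within $\frac12\beta^2\|\theta-\theta_n\|_\infty+o(1)$ of the pressure in Lemma \ref{Lpoly}. Now let $n\to\infty$.

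In case (iii), \eqref{avg} holds with uniform splittings, so \eqref{samp} holds. Fix $n$ and $\varepsilon\in(0,1)$. Let $\mu$ be the mean type under $\nu_n$, and take $m=\lfloor(1-\varepsilon)N/n\rfloor$. Draw the first $m$ blocks from $\nu_n^{\otimes m}$, and independently draw the type of a sample from $\mu^{\otimes N}$. With probability tending to one, the remaining sites can be filled so as to reach that type. Do so when possible, and fill them arbitrarily otherwise. Let $\nu'$ be the resulting law and $\bar\nu$ its average over permutations. Then $\bar\nu-\mu^{\otimes N}\to0$ in total variation.

Iterating (iii) gives $\beta^2Nd_N\ge d[K_\pi]$ for every $\pi$, once $N$ is large. Also $\Phi$ is concave in $\nu$, being an infimum of affine functions. Comparing each permuted copy of $\nu'$ with the matching $K_\pi$, we get
\[
\Phi(\bar\nu,\beta^2Nc_N)\ge\Phi(\nu',K_{\rm id})\ge\Phi(\nu_n^{\otimes m},K_{\rm id})=mn\,\alpha_n .
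\]
The second inequality is \eqref{chan}, with $\s$ the first $m$ blocks of $\s'$, so that $H(\s|\s')=0$. By Lemma \ref{Lmarg}(a), $\cP(\mu,\theta)\ge(1-\varepsilon)\alpha_n$. Thus $\sup_\mu\cP(\mu,\theta)\ge\alpha_n$ for every $n$. \qed

\section{Examples}

\subsection{The $p$-spin and bipartite models, and the REM}

Fix $p$ and a centered Gaussian family on $S^p$ with variances at most one. Attach an independent copy of it to each ordered $p$-tuple of distinct sites, sum the copies, and divide by the square root of their number. Put $E_\s=0$ if $N<p$. Then $d_N$ is an average over $p$-tuples, and a uniform tuple in a uniform block is a uniform tuple. So \eqref{avg} holds with uniform splittings, with equality when $N_1,N_2\ge p$. Two homogeneous instances are
\[
E_\s=\binom Np^{-1/2}\sum_{|X|=p}J_X\s_X,\qquad
E_\s=\frac1{\sqrt{N(N-1)}}\sum_{i\ne j}J_{ij}\s_i^1\s_j^2 .
\]
The first is the $p$-spin model, with $p$ even or odd. The second is the bipartite model, with $S=\{\pm1\}^2$. In both, $N\alpha_N$ is exactly superadditive, so every finite size gives a lower bound on the limit.

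Derrida's random energy model (REM), $c_N=\delta_{\s\tau}$, also satisfies \eqref{avg}. Since the condition is linear, Theorems \ref{T1}(b) and \ref{T3}(i) cover, for instance, the average of the REM and $3$-spin covariances. This model violates the condition of \cite{CDGG}. Its covariance is discontinuous in the overlap, so it also lies outside \cite{Ho,CHI}.

\subsection{Vector spins}

Let $S\subset\R^D$ be finite, and let $c_N(\s,\tau)=\xi(N^{-1}\sum_i\s_i\tau_i^T)$ be a covariance with $\xi$ continuous. This is case (ii) of Theorem \ref{T3}, so \eqref{formula} holds with no convexity or symmetry assumption on $\xi$. A one-body term $\sum_ih(\s_i)$ in the exponent is constant on each type, and the same proof adds $\mu\cdot h$ inside the supremum. For finitely supported spin distributions, this replaces the viscosity solutions in the formula of \cite{CHI} by an explicit variational expression.

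\subsection{The Edwards--Anderson model}

Let $w$ be a symmetric stochastic $N\times N$ matrix with zero diagonal. With Ising spins and independent standard Gaussians $J_{ij}$, set
\[
E_\s=\sum_{i,j}\sqrt{w_{ij}/N}\,J_{ij}\s_i\s_j,\qquad\delta=\frac1N\sum_{i,j}w_{ij}^2\le1 .
\]
Let $\alpha^{SK}$ be the limiting pressure for the covariance $(N^{-1}\sum_i\s_i\tau_i)^2$.

\begin{corollary}
There is an absolute constant $C$ such that
\[
0\le\alpha^{SK}-\alpha_N\le C(1+\beta^2)\,\delta^{1/9}.
\]
\end{corollary}

For nearest-neighbour couplings on a $D$-dimensional torus of side at least $3$, we have $\delta=1/(2D)$. So the Edwards--Anderson pressure never exceeds the SK pressure, and it converges to it as $D\to\infty$, uniformly in the volume. We do not claim that the exponent is optimal. For balanced models with finitely many species, the reduction to a single species is in \cite{BS,CIM}.

\begin{proof}
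Let $\mu$ be uniform and put $m(\rho)=\sum_{a,b}ab\,\rho(a,b)$. Here $\theta_N=1-m^2$, which is also the function $\theta$ of the SK model. Theorem \ref{T3} gives $\alpha_N=\alpha_N^\mu\le\cP(\mu,1-m^2)=\alpha^{SK}$.

For the other bound take $\nu=\mu^{\otimes N}$ and $K_k=\beta^2Nc_N+k\eta\Lambda$. Let $p^i\in\Pi_\mu$ be the path formed by the laws of $(\s_i,\tau_i)$ under the $\rho_k$. Apply \eqref{tan} with $K'_k=\sum_iq^i_k(\s_i,\tau_i)$ and optimize each $q^i$. By Lemma \ref{Lint}(a),(c),(d),
\[
\alpha_N\ge\frac1N\sum_iI_\mu(p^i)+\frac{\beta^2}{2r}\sum_k\big(1-\rho_k(c_N)\big)-r\eta .
\]
Now $Nc_N=\sum_i\s_i\tau_iR_i$ with $R_i=\sum_jw_{ij}\s_j\tau_j$. Since $\sum w_{ij}x_ix_j\le\sum x_i^2$,
\[
N\rho_k(c_N)\le\sum_im(p_k^i)^2+\sum_i(\Var_{\rho_k}R_i)^{1/2}.
\]
Lemma \ref{Lconc} applies to each $R_i$, with the group of spin flips. Moreover $I_\mu(p^i)+\frac{\beta^2}2\int(1-m(p^i)^2)\ge\alpha^{SK}$ for each $i$. Therefore
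\[
\alpha_N\ge\alpha^{SK}-r\eta-\frac{\beta^2}2\Big[24\Big(\frac1r+\frac{r^2\delta}\eta\Big)\Big]^{1/2}.
\]
Choose $r=\lceil2\delta^{-2/9}\rceil$ and $\eta=\delta^{1/3}$.
\end{proof}

\subsection{A model without a limit}\label{counter}

We prove Theorem \ref{T1}(c). Let $n\le N/2$ be even. For any $\s\in\{\pm1\}^N$, a uniform sample of $n$ distinct sites has spin sum zero with probability at most $C_0n^{-1/2}$, where $C_0$ is absolute. Indeed, suppose that $\s$ has $j$ plus signs with $0<j<N$, and let $B_l$ be binomial with parameters $l$ and $j/N$. The probability equals
\[
\mathbb P(B_n=n/2)\,\frac{\mathbb P(B_{N-n}=j-n/2)}{\mathbb P(B_N=j)} .
\]
The first factor is at most $n^{-1/2}$, and the ratio is bounded by Stirling's formula.

Choose even integers with $n_{k+1}>2n_k$ and $C_0\sum_kn_k^{-1/2}\le1/4$. Let $\chi_N(\s)$ be the indicator that $\s_1+\dots+\s_{n_k}\ne0$ for all $n_k\le N$. With $\pi$ a uniform permutation, define
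\[
c_N(\s,\s)=1,\qquad c_N(\s,\tau)=\E_\pi\big[\chi_N(\pi\s)\chi_N(\pi\tau)\big]\quad(\s\ne\tau).
\]
This is a Gram matrix plus a nonnegative diagonal matrix, hence a covariance, and it is permutation invariant. Under a uniform splitting, the mean of $c_{N_j}(\pi_j\s,\pi_j\tau)$ is at least the probability that a uniform ordering of the $N$ sites passes all the tests with $n_k\le N_j$, for both $\s$ and $\tau$. For $\s\ne\tau$ this is at least $c_N(\s,\tau)$. So \eqref{avg} holds.

Recall from \cite{De} that the limiting pressure of $2^{N+o(N)}$ independent unit Gaussians is
\[
\alpha^{REM}(\beta)=\min_{0<x\le1}\Big\{\frac{\log2}x+\frac{\beta^2x}2\Big\},
\]
which is strictly increasing in $\beta$. For $N=n_k$, the $\binom N{N/2}$ configurations of zero magnetization have independent energies. Hence $\liminf_k\alpha_{n_k}\ge\alpha^{REM}(\beta)$. For $N=2n_k$, a union bound gives $c_N\ge1/2$, that is, $d_N\le\frac121_{\{\s\ne\tau\}}$. By \eqref{max} and Lemma \ref{Lint}(b),
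\[
\limsup_k\alpha_{2n_k}\le\alpha^{REM}(\beta/\sqrt2)<\alpha^{REM}(\beta).
\]
So $\alpha_N$ has no limit. \qed

\end{document}
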